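\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prob}[thrm]{Problem}
\newtheorem{conv}[thrm]{Convention}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Om}{\overline{\Omega}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We prove that a smooth bounded strictly pseudoconvex domain in $\C^{n+1}$ is a critical point of the isoperimetric quotient of Fefferman's hypersurface measure if and only if a biholomorphism with constant Jacobian maps it onto a ball. The critical domains are those whose Fefferman contact form has a divergence free pseudohermitian torsion. The result holds on every Stein domain with an exact holomorphic volume form, and exactness cannot be dropped. In particular, if a contractible or subcritical Stein domain has a pseudo-Einstein contact form of constant Webster curvature on its boundary, then it is the ball. We also prove a sharp Heintze-Karcher type inequality for the Webster curvature.
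\end{abstract}

\title[An Alexandrov type theorem for Fefferman's measure]{An Alexandrov type theorem for Fefferman's measure and pseudo-Einstein structures with a divergence free torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Alexandrov's theorem \cite{A} states that a closed embedded hypersurface of constant mean curvature in Euclidean space is a sphere. Equivalently, balls are the only critical points of the isoperimetric quotient. Reilly \cite{Re} gave a proof by integral formulas, which Ros \cite{Ro} arranged in two steps. An inequality of Heintze-Karcher type bounds the enclosed volume by the integral of the reciprocal of the mean curvature, and Minkowski's formula shows that equality holds when the mean curvature is constant. Equality then produces a function whose Hessian is a multiple of the metric, as in Obata's theorem \cite{O}.

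Complex analysis has its own isoperimetric problem. Fefferman \cite{F} attached to the boundary $M$ of a strictly pseudoconvex domain $\Omega\subset\C^{n+1}$ a measure $\mu$ that is invariant under biholomorphisms with Jacobian one. Up to a constant, it is the volume $\theta\wedge(d\theta)^n$ of a distinguished contact form $\theta$, which we call the \emph{Fefferman form}. If $V$ denotes the volume, the quotient
\begin{equation}\label{e:quot}
\mathcal Q(\Omega)=\mu(M)^{n+2}/V(\Omega)^{n+1}
\end{equation}
is invariant under all biholomorphisms with constant Jacobian. It was studied by Barrett \cite{B}, Hammond \cite{H} and Barrett and Hammond \cite{BH}. Hammond found the Euler equation in $\C^2$, which says that the Webster scalar curvature $R$ of $\theta$ is constant. Their work leads to the following analogue of Alexandrov's problem.

\begin{prob}\label{prob}
Is every critical point of $\mathcal Q$ the image of a ball under a biholomorphism with constant Jacobian?
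\end{prob}

Hammond identified the solutions under additional hypotheses. When $M$ is known to be CR equivalent to the sphere, the answer follows from the theorem of Jerison and Lee \cite{JL}. That theorem was extended by X.~Wang \cite{W} to conformal classes containing a torsion-free Einstein contact form. S.-Y.~Li \cite{Li1,Li2} and Li and Luk \cite{LL} characterized the ball among domains in $\C^{n+1}$ by conditions involving the Webster curvature and Fefferman's Monge-Amp\`ere operator, see also \cite{LW1}. These are the earlier results closest to ours. Pseudo-Einstein structures of constant curvature were also studied in \cite{CCKL} on spherical CR manifolds and in \cite{CCC} in connection with the torsion flow. To our knowledge, Problem~\ref{prob} has remained open without a further hypothesis.

Our first purpose is to solve it in every dimension.

\begin{thrm}\label{main1}
Let $\Omega\subset\C^{n+1}$, $n\ge1$, be a bounded strictly pseudoconvex domain with smooth boundary. The following are equivalent.
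\begin{itemize}
\item[a)] $\Omega$ is a critical point of $\mathcal Q$.
\item[b)] The Fefferman form has constant Webster scalar curvature.
\item[c)] The Fefferman form has a divergence free pseudohermitian torsion.
\item[d)] There is a biholomorphism of $\Omega$ onto a ball, with Jacobian one, which extends to a diffeomorphism of the closures.
\end{itemize}
\end{thrm}

We assume nothing about the convexity or the topology of $\Omega$, or about the sign of $R$. As a consequence, $\mathcal Q$ has no local maximum and no local minimum, see Corollary~\ref{c:noext}.

The Fefferman form is defined on the boundary of any Stein domain with a holomorphic volume form $\Theta$. We allow $\Theta$ to take values in a flat unitary line bundle $L$, see Section~\ref{ss:stein}. Theorem~\ref{main1} will follow from our second main result.

\begin{thrm}\label{main2}
Let $\Omega$ be a Stein domain of dimension $n+1\ge2$ with boundary $M$ and a holomorphic volume form $\Theta$. Let $\theta$ be the Fefferman form.
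\begin{itemize}
\item[a)] If $R>0$, then
\begin{equation}\label{e:HK}
V(\Omega)\le\int_M\frac nR\,d\mu .
\end{equation}
Equality holds if and only if $(\Omega,\Theta)$ is isomorphic to a ball with the form $dz^1\wedge\dots\wedge dz^{n+1}$.
\item[b)] If $R$ is constant and the class of $\Theta$ in $H^{n+1}(\Om;L)$ vanishes, then $(\Omega,\Theta)$ is isomorphic to a ball with the form $dz^1\wedge\dots\wedge dz^{n+1}$.
\end{itemize}
\end{thrm}

The cohomological condition in b) cannot be removed, even for domains in $\C^{n+1}$, see Section~\ref{s:ex}. On many domains it is automatic, and we obtain a statement about all pseudo-Einstein contact forms.

\begin{cor}\label{main3}
Let $\Omega$ be a Stein domain of dimension $n+1\geq2$ which is subcritical or has the integral homology of a point. If $\partial\Omega$ carries a pseudo-Einstein contact form $\theta$ of constant Webster scalar curvature, then $\Omega$ is biholomorphic to the ball and $(\partial\Omega,\theta)$ is a standard Sasakian sphere.

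In particular, suppose that a pseudohermitian structure on $S^3$ has constant Webster curvature and a divergence free torsion. If it bounds a Stein domain, then it is standard up to a homothety.
\end{cor}

Part of our argument resembles one of Ivanov and Vassilev \cite{IV}. In their proof of a CR Obata theorem, a divergence free torsion makes the Reeb derivative of an extremal eigenfunction extremal again. Comparing the two functions forces the torsion to vanish, and a Riemannian Hessian equation then identifies the sphere. (For the eigenvalue problem, the divergence condition was later removed in \cite{LW2}.) In our problem the divergence condition is the Euler equation itself. The role of the eigenfunction is played by a holomorphic primitive of $\Theta$. By Lemma~\ref{l:reeb}, its Reeb derivative is again a primitive, up to a constant factor and a torsion term. This gives a Minkowski formula, and it shows that the torsion vanishes if $M$ is star-shaped, see Proposition~\ref{p:mink}.

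To remove the star-shapedness we apply the same identity to the gradient of the potential of a Ricci-flat K\"ahler metric on $\Omega$. The result is the Reilly type formula of Proposition~\ref{p:reilly}. From there we follow the scheme of Reilly and Ros. The auxiliary function in that formula is a K\"ahler version of the one used by Weinberger \cite{We}. Complex Hessian equations were used for a similar purpose, with the Euclidean Levi curvatures in place of $R$, by Martino and Montanari \cite{MM}. We do not treat those curvatures, nor Stein fillings with singular points.

\begin{conv}\hfill
\begin{enumerate}
\item[a)] We put $N=n+1$ and $a=R/n$. Greek indices run from $1$ to $n$, Latin indices run from $1$ to $N$, and repeated indices are summed.
\item[b)] We use $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. The unit sphere with $\theta=d^c|z|^2$ has $R=n(n+1)$.
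\item[c)] All manifolds are connected. Functions and forms on $\Om$ are smooth up to the boundary.
\end{enumerate}
\end{conv}

\section{Pseudohermitian manifolds and the Fefferman contact form}

This section fixes the notation and states the results from the literature that we use.

\subsection{The Tanaka-Webster connection}
We follow \cite{L}. Let $(M,\theta)$ be a strictly pseudoconvex pseudohermitian manifold of dimension $2n+1$ with Reeb field $\xi$. A \emph{unitary coframe} consists of $(1,0)$-forms $\theta^\alpha$ with $\theta^\alpha(\xi)=0$ and $d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}$. The connection forms, which are skew-Hermitian, and the symmetric torsion tensor $A$ satisfy
\begin{equation}\label{e:str1}
d\theta^\alpha=\theta^\beta\wedge\omega_\beta{}^\alpha+\theta\wedge\tau^\alpha,\qquad \tau^\alpha=A_{\bar\alpha\bar\beta}\,\theta^{\bar\beta}.
\end{equation}
The trace $\phi=\omega_\alpha{}^\alpha$ is purely imaginary, and
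\begin{equation}\label{e:str2}
d\phi=R_{\alpha\bar\beta}\,\theta^\alpha\wedge\theta^{\bar\beta}+A_{\alpha\beta,\bar\beta}\,\theta^\alpha\wedge\theta-A_{\bar\alpha\bar\beta,\beta}\,\theta^{\bar\alpha}\wedge\theta .
\end{equation}
Here $R_{\alpha\bar\beta}$ is the Webster Ricci tensor and $R=R_{\alpha\bar\alpha}$. The torsion is \emph{divergence free} if $A_{\alpha\beta,\bar\beta}=0$. The form $\theta$ is \emph{pseudo-Einstein} if $R_{\alpha\bar\beta}=a\delta_{\alpha\beta}$ when $n\ge2$, and if $R_{,1}=iA_{11,\bar1}$ when $n=1$.

A $p$-form on $M$ has \emph{type $(p,0)$} if it is a combination of wedge products of $\theta,\theta^1,\dots,\theta^n$. We say that a form $\zeta$ of type $(N,0)$ \emph{normalizes} $\theta$ if locally, in a suitable unitary coframe,
\begin{equation}\label{e:norm}
\zeta=\theta\wedge\sigma,\qquad \sigma=\iota_\xi\zeta=\theta^1\wedge\dots\wedge\theta^n .
\end{equation}
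In this case
\begin{equation}\label{e:mu}
d\mu:=\frac1{n!}\,\theta\wedge(d\theta)^n=i^{n^2}\zeta\wedge\bar\sigma .
\end{equation}
Multiplying $\theta$ by $e^\kappa$ multiplies $\theta\wedge\sigma$ by $e^{(n+2)\kappa/2}$. Hence a nowhere vanishing $\zeta$ normalizes exactly one positive contact form. A contact form is pseudo-Einstein if and only if it is locally normalized by a closed form. This is proved in \cite{L} for $n\ge2$ and in \cite{Hi,CY} for $n=1$.

\subsection{Stein domains with a volume form}\label{ss:stein}
A \emph{Stein domain} is a relatively compact domain $\Omega=\{r<0\}$ in a complex manifold of dimension $N\ge2$, where $r$ is smooth and strictly plurisubharmonic near $\Om$, and $dr\ne0$ on $M=\partial\Omega$. The boundary is connected. The domain is \emph{subcritical} if $r$ can be chosen to be a Morse function without critical points of index $N$.

A \emph{holomorphic volume form} is a nowhere vanishing $(N,0)$-form $\Theta$ on $\Om$, holomorphic in $\Omega$, with values in a flat unitary line bundle $L$. In a parallel unit frame of $L$ it is an ordinary form, determined up to a constant of modulus one. Thus products such as $\Theta\wedge\bar\Theta$ are globally defined. We set
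\[
dV=i^{N^2}\Theta\wedge\bar\Theta,\qquad V(\Omega)=\int_\Omega dV .
\]
The pull-back $\zeta$ of $\Theta$ to $M$ is closed and nowhere zero. The \emph{Fefferman form} is the contact form $\theta$ normalized by $\zeta$. For domains in $\C^N$ we take $\Theta=dz^1\wedge\dots\wedge dz^N$ unless stated otherwise.

For any defining function $r$, define a volume form $dS_r$ on $M$ by $dr\wedge dS_r=dV$. For every complex vector $Y$ at a point of $M$ we have
\begin{equation}\label{e:dS}
\iota_YdV|_M=(Yr)\,dS_r .
\end{equation}
Write $d^cr|_M=f\theta$ with $f>0$, and write $\xi=W+\bar W$ with $W$ of type $(1,0)$. Since $d^cr=-i\partial r$ on $M$, we have $Wr=if$. Moreover, $\bar\sigma$ is the pull-back of $\iota_{\bar W}\bar\Theta$. Hence \eqref{e:mu} and \eqref{e:dS} give
\begin{equation}\label{e:fdS}
d\mu=i^{n^2}\Theta\wedge\iota_{\bar W}\bar\Theta\,|_M=i\,\iota_{\bar W}dV|_M=f\,dS_r .
\end{equation}

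\subsection{Three analytic results}
Let $\Omega$ be a Stein domain and let $E$ be a holomorphic line bundle over a neighborhood of $\Om$.
\begin{itemize}
\item[(A)] If $dV$ is a smooth positive volume form on $\Om$, there is a strictly plurisubharmonic $u\in C^\infty(\Om)$ with $(dd^cu)^N=N!\,dV$ and $u|_M=0$. See \cite{CKNS} for domains in $\C^N$ and \cite[Theorem 1.1]{GL} for manifolds. A large multiple of $r$ is the subsolution required there.
\item[(B)] For $q\ge1$, a $\bar\partial$-closed $E$-valued $(p,q)$-form that is smooth on $\Om$ is $\bar\partial$ of a form that is smooth on $\Om$. This is Kohn's theorem, see \cite{FK}.
\item[(C)] A smooth CR section of $E|_M$ extends to a section that is smooth on $\Om$ and holomorphic in $\Omega$, see \cite{KR}. The case of sections reduces to that of functions, because $E$ is a direct summand of a trivial bundle near $\Om$.
\end{itemize}

\section{The vertical derivative of the canonical form}

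No filling is needed in this section. We assume that $(M,\theta)$ is closed and that $\theta$ is normalized by a closed form $\zeta$ with values in a flat unitary line bundle.

\subsection{The divergence free torsion and the vertical derivative}
Put
\[
\gamma=\sum_\alpha\theta^1\wedge\dots\wedge\theta^{\alpha-1}\wedge\tau^\alpha\wedge\theta^{\alpha+1}\wedge\dots\wedge\theta^n .
\]
Every term of $\bar\gamma$ contains one of the forms $\theta^\alpha$, and $A$ is symmetric. Hence
\begin{equation}\label{e:gamma}
\sigma\wedge\bar\gamma=0,\qquad \gamma\wedge\bar\gamma=-|A|^2\,\sigma\wedge\bar\sigma,\qquad |A|^2=A_{\alpha\beta}A_{\bar\alpha\bar\beta}.
\end{equation}

\begin{lemma}\label{l:reeb}
We have
\begin{equation}\label{e:reeb}
\Lie_\xi\zeta=d\sigma=ia\,\zeta+\theta\wedge\gamma,\qquad R_{,\alpha}=in\,A_{\alpha\beta,\bar\beta}.
\end{equation}
In particular, $R$ is constant if and only if the torsion is divergence free.
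\end{lemma}

\begin{proof}
By \eqref{e:str1}, $d\sigma=-\phi\wedge\sigma+\theta\wedge\gamma$. Since $d\theta\wedge\sigma=0$, we obtain $0=d\zeta=\theta\wedge\phi\wedge\sigma$. Thus $\phi$ has no $\theta^{\bar\alpha}$ components. As $\phi$ is imaginary, $\phi=-ic\,\theta$ for a real function $c$, and
\[
d\phi=c\,\theta^\alpha\wedge\theta^{\bar\alpha}-i\,dc\wedge\theta .
\]
Comparison with \eqref{e:str2} gives $c=a$ and $-ia_{,\alpha}=A_{\alpha\beta,\bar\beta}$. Cartan's formula gives $\Lie_\xi\zeta=d\sigma$, which proves \eqref{e:reeb}. Finally, a real function with $R_{,\alpha}=0$ is constant along the contact distribution, hence constant.
\end{proof}

Thus, if $d\beta=\zeta$ and the torsion is divergence free, then $d(\Lie_\xi\beta)$ is a constant multiple of $\zeta$ plus the torsion term $\theta\wedge\gamma$. The next identity is insensitive to that term, and all our integral formulas come from it.

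\begin{lemma}\label{l:basic}
For every form $\beta$ of type $(n,0)$ on $M$, with values in the same bundle as $\zeta$,
\begin{equation}\label{e:basic}
i^{n^2}\int_Md\beta\wedge\bar\sigma=i^{N^2}\int_Ma\,\beta\wedge\bar\zeta .
\end{equation}
\end{lemma}

\begin{proof}
Modulo $\theta$, the form $\beta$ is a multiple of $\sigma$. Hence $\beta\wedge\theta\wedge\bar\gamma=0$ by \eqref{e:gamma}. Stokes' theorem and \eqref{e:reeb} give
\[
\int_Md\beta\wedge\bar\sigma=-(-1)^n\int_M\beta\wedge d\bar\sigma=(-1)^ni\int_Ma\,\beta\wedge\bar\zeta .
\]
It remains to note that $i^{n^2}(-1)^ni=i^{N^2}$.
\end{proof}

\subsection{The Minkowski formula and the star-shaped case}
Suppose that $\zeta=d\beta$ with $\beta$ of type $(n,0)$. Define the complex \emph{support function} $s$ by $\beta\equiv-is\,\sigma$ modulo $\theta$. Equivalently,
\begin{equation}\label{e:supp}
i^{N^2}\beta\wedge\bar\zeta=s\,d\mu .
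\end{equation}
For a hypersurface in $\C^N$ we may take $\beta=\iota_Z\Theta$ with $Z=\frac1Nz^j\partial_j$. By \eqref{e:dS}, the condition $\re s>0$ then means that $M$ is strictly star-shaped with respect to the origin.

\begin{prop}\label{p:mink}
If $\zeta=d\beta$ with $\beta$ of type $(n,0)$, then
\begin{equation}\label{e:mink}
\mu(M)=\int_Ma\,s\,d\mu .
\end{equation}
If in addition the torsion is divergence free, then $\int_Ms\,|A|^2\,d\mu=0$. In particular, $A=0$ if $\re s>0$.
\end{prop}

\begin{proof}
Formula \eqref{e:mink} follows from \eqref{e:basic}, \eqref{e:mu} and \eqref{e:supp}.

Suppose that the torsion is divergence free. Then $a$ is constant, and $a\ne0$ by \eqref{e:mink}. The form $\eta=\sigma-ia\beta$ satisfies
\[
d\eta=\theta\wedge\gamma,\qquad \eta\equiv(1-as)\,\sigma\pmod\theta .
\]
From \eqref{e:reeb} we have $\Lie_\xi\sigma=ia\sigma+\gamma$. Differentiating the relations $d\theta\wedge\sigma=0$ and $\sigma\wedge\bar\gamma=0$ along $\xi$ gives
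\[
d\theta\wedge\gamma=0,\qquad \sigma\wedge\Lie_\xi\bar\gamma=-\gamma\wedge\bar\gamma .
\]
Since $\theta\wedge\gamma$ is closed, the first of these shows that $\theta\wedge d\gamma=0$. Thus $d\gamma=\theta\wedge\Lie_\xi\gamma$, and
\[
0=\int_Md(\eta\wedge\bar\gamma)=\int_M\theta\wedge\gamma\wedge\bar\gamma+\int_M(1-as)\,\theta\wedge\sigma\wedge\Lie_\xi\bar\gamma=a\int_Ms\,\theta\wedge\gamma\wedge\bar\gamma .
\]
Now use \eqref{e:gamma}.
\end{proof}

\section{The Hessian of the Ricci-flat potential}

In this section $\Omega$ is a Stein domain with a holomorphic volume form $\Theta$, which need not be exact.

\subsection{The Ricci-flat potential}
Let $u$ be the solution given by (A) for $dV=i^{N^2}\Theta\wedge\bar\Theta$. By the maximum principle and Hopf's lemma, $u$ is a defining function of $\Omega$. Consider the K\"ahler form $\omega=dd^cu=ig_{j\bar k}\,dz^j\wedge d\bar z^k$ and its Levi-Civita connection $D$. The holomorphic form $\Theta$ has constant length. It is therefore parallel, and $g$ is Ricci-flat.

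Let $u_{jk}$ denote the $(2,0)$ part of the covariant Hessian of $u$, and put
\[
\Delta=g^{j\bar k}\partial_j\partial_{\bar k},\qquad U=g^{j\bar k}u_{\bar k}\,\partial_j,\qquad P=|\partial u|^2-u,\qquad dS=dS_u .
\]
The function $P$ is positive on $\Om$. Since $u_{j\bar k}=g_{j\bar k}$, we have
\begin{equation}\label{e:DU}
D_jU^k=\delta_j^k,\qquad P_{\bar j}=u_k\,D_{\bar j}U^k .
\end{equation}

\begin{lemma}\label{l:pot}
Let $f=P^{1/(N+1)}$. Then $d^cu|_M=f\theta$, and
\begin{equation}\label{e:flux}
\int_MP\,dS=\int_Mf^N\,d\mu=N\,V(\Omega),\qquad \int_M\bar UP\,dS=\int_\Omega|u_{jk}|^2\,dV .
\end{equation}
Along $M$, the $(1,0)$ part of the Reeb field is
\begin{equation}\label{e:W}
W=\frac{if}{P}\,U+iY_f ,
\end{equation}
where $Y_f\in T^{1,0}M$ is defined by $g(Y_f,\bar Y)=\bar Yf$ for all $Y\in T^{1,0}M$.
\end{lemma}

\begin{proof}
Write $d^cu|_M=f_0\theta$. We have $du\wedge d^cu\wedge\omega^n=n!\,|\partial u|^2dV$, and $|\partial u|^2=P$ on $M$. Hence $f_0^N\,d\mu=P\,dS$. By \eqref{e:fdS}, $d\mu=f_0\,dS$. Thus $f_0=f$.

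For any function $\psi$, the divergence theorem and \eqref{e:dS} give
\[
\int_\Omega\Delta\psi\,dV=\int_M\bar U\psi\,dS .
\]
The choice $\psi=u$ proves the first formula in \eqref{e:flux}. By \eqref{e:DU},
\[
\Delta P=|u_{jk}|^2+u_k\,g^{l\bar j}D_lD_{\bar j}U^k .
\]
The last term vanishes, because $D_{\bar j}D_lU^k=0$ and the traced commutator of the two derivatives is the Ricci tensor. The choice $\psi=P$ now proves the second formula.

The vector $U$ is orthogonal to $T^{1,0}M$. Since $Uu=P$ and $Wu=if$ on $M$, the component of $W$ along $U$ is as stated. On $M$ we have $\omega=df\wedge\theta+f\,d\theta$. For $Y\in T^{1,0}M$ this gives $ig(W,\bar Y)=\omega(\xi,\bar Y)=-\bar Yf$, which determines the other component.
\end{proof}

\subsection{A Reilly type formula}

\begin{prop}\label{p:reilly}
With the above notation,
\begin{equation}\label{e:reilly}
\int_Ma\,f^{2N}\,d\mu+\int_\Omega|u_{jk}|^2\,dV+(2N+1)\int_Mf^{2N}|Y_f|^2\,dS=N^2\,V(\Omega).
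\end{equation}
\end{prop}

\begin{proof}
Let $Z$ be a smooth vector field of type $(1,0)$ on $\Om$, and let $\beta=\iota_Z\Theta$. Since $\Theta$ is parallel,
\[
d\beta=(D_jZ^j)\,\Theta+d\bar z^k\wedge\iota_{D_{\bar k}Z}\Theta .
\]
We take the wedge product with $\iota_{\bar W}\bar\Theta$ and use $d\bar z^k\wedge\iota_{\bar W}\bar\Theta=d\bar z^k(\bar W)\,\bar\Theta$. With \eqref{e:fdS} and \eqref{e:dS} we find, on $M$,
\[
i^{n^2}d\beta\wedge\bar\sigma=(D_jZ^j)\,d\mu+i^{n^2}(-1)^n\,\iota_{D_{\bar W}Z}\Theta\wedge\bar\Theta=\Big[f\,D_jZ^j-i\,\partial u(D_{\bar W}Z)\Big]dS .
\]
We also have $i^{N^2}\beta\wedge\bar\zeta=(Zu)\,dS$. Thus Lemma~\ref{l:basic} becomes
\begin{equation}\label{e:Z}
\int_Ma\,(Zu)\,dS=\int_M\Big[f\,D_jZ^j-i\,\partial u(D_{\bar W}Z)\Big]dS .
\end{equation}

Now take $Z=f^NU$. On $M$ we have $(Zu)\,dS=f^NP\,dS=f^{2N}d\mu$. By \eqref{e:DU},
\[
f\,D_jZ^j=NP+Nf^N\,Uf,\qquad \partial u(D_{\bar W}Z)=P\,\bar W(f^N)+f^N\,\bar WP=(2N+1)f^{2N}\,\bar Wf .
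\]
By \eqref{e:W}, $-i\bar Wf=-f^{-N}\bar Uf-|Y_f|^2$. The integrand on the right of \eqref{e:Z} is therefore
\[
NP+Nf^N\,Uf-(2N+1)f^N\,\bar Uf-(2N+1)f^{2N}|Y_f|^2 .
\]
Since $P=f^{N+1}$, its real part is
\[
NP-\re(\bar UP)-(2N+1)f^{2N}|Y_f|^2 .
\]
Taking real parts in \eqref{e:Z} and using \eqref{e:flux} proves \eqref{e:reilly}.
\end{proof}

\subsection{The extremal case}
The following is the K\"ahler form of a classical rigidity statement of Obata type, cf.\ \cite{T,Re}. We include a proof because we need the map to be holomorphic and to preserve the volume form.

\begin{lemma}\label{l:ball}
If $u_{jk}=0$ on $\Omega$, then $L$ is trivial, and there is a diffeomorphism $F$ of $\Om$ onto a closed ball in $\C^N$ which is holomorphic in $\Omega$ and satisfies $F^*(dz^1\wedge\dots\wedge dz^N)=\Theta$.
\end{lemma}

\begin{proof}
Let $G=\omega(\cdot,J\cdot)$ be the Riemannian metric. The hypothesis says that $D^2u=G$ and that $U$ is holomorphic. The gradient of $u$ is $U+\bar U$, and it points outward along $M$. Hence the flow $\Phi_t$ of $-(U+\bar U)$ is defined on $\Om$ for all $t\geq0$. It consists of holomorphic embeddings with $\Phi_t^*G=e^{-2t}G$.

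A minimum point $o$ of $u$ is fixed by the flow, so $\Phi_t(\Om)$ shrinks to $o$. The curvature tensor satisfies $|Rm|(x)=e^{-2t}|Rm|(\Phi_t(x))$. Letting $t\to\infty$ shows that $G$ is flat.

Choose holomorphic coordinates $w$ centered at $o$ with $\omega=dd^c|w|^2$. Near $o$ we have $u-u(o)=|w|^2$, because the two sides have the same Hessian and both vanish to second order at $o$. By \eqref{e:DU}, $P$ is constant, so $|\partial u|^2=u-u(o)$ on $\Om$. It follows that
\[
u\circ\Phi_t-u(o)=e^{-2t}\big(u-u(o)\big).
\]
For large $t$, the map $F=e^t\,w\circ\Phi_t$ is therefore an embedding of $\Om$, holomorphic in $\Omega$, with $|F|^2=u-u(o)$. It maps $\Omega$ properly into the ball of radius $\sqrt{-u(o)}$, hence onto it.

Now $\Omega$ is simply connected, so $L$ is trivial. Since $dd^c|F|^2=\omega$, the holomorphic function $F^*(dz^1\wedge\dots\wedge dz^N)/\Theta$ has modulus one and is constant. A rotation makes this constant equal to one.
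\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{main2}}
a) Suppose $a>0$. By \eqref{e:flux}, the Cauchy-Schwarz inequality and \eqref{e:reilly},
\[
N^2V(\Omega)^2=\Big(\int_Mf^N\,d\mu\Big)^2\le\int_Ma\,f^{2N}\,d\mu\int_M\frac{d\mu}a\le\Big(N^2V(\Omega)-\int_\Omega|u_{jk}|^2\,dV\Big)\int_M\frac{d\mu}{a}.
\]
This proves \eqref{e:HK}. If equality holds, then $u_{jk}=0$ and Lemma~\ref{l:ball} applies. Conversely, on a ball $a$ is constant and $\Theta$ has a holomorphic primitive, so equality follows from \eqref{e:aV} below.

b) Since the class of $\Theta$ vanishes, $\Theta=d\beta$ for an $L$-valued $n$-form $\beta$ on $\Om$. We first arrange that $\beta$ has type $(n,0)$. Let $q$ be the largest integer for which the $(n-q,q)$ component of $\beta$ is not zero, and suppose that $q\geq1$. This component is $\bar\partial$-closed, because $d\beta$ has type $(N,0)$. By (B) it equals $\bar\partial v$ for some $v$. Replacing $\beta$ by $\beta-dv$ lowers $q$, and after finitely many steps $q=0$.

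By \eqref{e:supp} and Stokes' theorem,
\[
\int_Ms\,d\mu=i^{N^2}\int_M\beta\wedge\bar\Theta=V(\Omega).
\]
As $a$ is constant, the Minkowski formula \eqref{e:mink} becomes
\begin{equation}\label{e:aV}
\mu(M)=a\,V(\Omega).
\end{equation}
Hence $a>0$ and equality holds in \eqref{e:HK}. The conclusion follows from a). \qed

\subsection{Proof of Theorem~\ref{main1}}
The domain $\Omega$ is a Stein domain, and $dz^1\wedge\dots\wedge dz^N$ is exact. By Lemma~\ref{l:reeb}, b) and c) are equivalent. By Theorem~\ref{main2} and Lemma~\ref{l:ball}, b) implies d). The converse holds because a map as in d) preserves the Fefferman form. By Proposition~\ref{p:euler}, $\Omega$ is critical if and only if $a$ is identically equal to $\mu(M)/V(\Omega)$. By \eqref{e:aV}, this holds if and only if $a$ is constant. Thus a) and b) are equivalent. \qed

\subsection{Proof of Corollary~\ref{main3}}
Cover $M$ by open sets on which $\theta$ is normalized by closed forms. The ratio of two of these forms is a CR function of modulus one, hence it is locally constant. The forms therefore define a nowhere vanishing CR section $\zeta$ of $K_\Omega|_M\otimes L$, where $K_\Omega$ is the canonical bundle and $L$ is a flat unitary line bundle on $M$.

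We claim that $L$ extends to a flat unitary bundle on $\Om$ with $H^N(\Om;L)=0$. Suppose first that $\Omega$ is subcritical. Then $\Om$ is built from a collar of $M$ by attaching handles of index at least $N+1\ge3$. Thus $\pi_1(M)=\pi_1(\Om)$, and $L$ extends. Moreover, $\Om$ has the homotopy type of a complex of dimension less than $N$, so $H^N(\Om;L)=0$. Suppose instead that $\Omega$ has the integral homology of a point. Then $H_1(M;\Z)=0$ by duality, so $L$ is trivial, and $H^N(\Om;\C)=0$. This proves the claim.

By (C), $\zeta$ extends to a holomorphic $L$-valued form $\Theta$. Its zero set is a compact analytic hypersurface of the Stein manifold $\Omega$, so it is empty. Thus $\theta$ is the Fefferman form of $\Theta$, and Theorem~\ref{main2} b) applies.

For the last statement, a three dimensional structure with constant $R$ and a divergence free torsion is pseudo-Einstein by definition. By a theorem of Eliashberg \cite{E}, a Stein domain with boundary $S^3$ is diffeomorphic to the ball. \qed

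\section{Some examples}\label{s:ex}

We first show that the hypotheses of Theorem~\ref{main2} b) and Corollary~\ref{main3} are needed. Consider
\[
\Omega=\Big\{z\in(\C^*)^N:\ \sum_j(\log|z^j|)^2<1\Big\},\qquad \Theta=\frac{dz^1}{z^1}\wedge\dots\wedge\frac{dz^N}{z^N}.
\]
In the coordinates $\log z^j$, the real rotations and the imaginary translations preserve $\Theta$ and act transitively on the boundary. Hence $R$ is constant. The domain is not a ball, and $\Theta$ has a nonzero period over the torus $|z^j|=1$.

A simply connected example is the domain $\{|z|^2<2\}$ in the quadric $\sum_j(z^j)^2=1$ of $\C^{N+1}$, with its $SO(N+1)$-invariant volume form. The boundary is homogeneous, so $R$ is constant, and the domain retracts onto $S^N$. Finally, the left-invariant structures on $S^3$ with nonzero torsion have constant $R$ and a divergence free torsion. These are Rossi's examples, which bound no Stein domain.

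The two families of domains in the next proof exhibit the ball as a saddle point of $\mathcal Q$. In $\C^2$ this behavior was found by Barrett and Hammond \cite{BH}.

\begin{cor}\label{c:noext}
In the $C^\infty$ topology, $\mathcal Q$ has no local maximum and no local minimum among the smooth bounded strictly pseudoconvex domains of $\C^N$, $N\geq2$.
\end{cor}

\begin{proof}
A local extremum is critical, so it satisfies d) of Theorem~\ref{main1}. A perturbation of the ball can be shrunk slightly and then pulled back by the map in d), without changing $\mathcal Q$. It is therefore enough to consider the unit ball $B$.

Let $\Omega_\epsilon$ be the image of $B$ under $(z^1+\frac\epsilon3(z^1)^3,z^2,\dots,z^N)$. The Jacobian is $h=1+\epsilon(z^1)^2$, and the Fefferman form of $\Omega_\epsilon$ pulls back to $|h|^{2/(N+1)}d^c|z|^2$. If $m$ is the mean of $|z^1|^4$ over the sphere, then
\[
\frac{\mu(\partial\Omega_\epsilon)}{\mu(\partial B)}=1+\frac{N^2m}{(N+1)^2}\,\epsilon^2+O(\epsilon^4),\qquad \frac{V(\Omega_\epsilon)}{V(B)}=1+\frac{Nm}{N+2}\,\epsilon^2 .
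\]
Since $\frac1{N+1}>\frac1{N+2}$, we have $\mathcal Q(\Omega_\epsilon)>\mathcal Q(B)$ for small $\epsilon\neq0$.

Next let $\Omega=\{q<1\}$ with $q=|z|^2+\epsilon|z^1|^4/|z|^2$, and write $d^cq|_M=f\theta$. This is a connection form on the Hopf bundle, so $c=\int_Mf^Nd\mu$ does not depend on $\epsilon$. By \eqref{e:fdS} and the homogeneity of $q$, we have $\int_Mf^{-1}d\mu=NV(\Omega)$. H\"older's inequality gives
\[
\mathcal Q(\Omega)\le cN^N=\mathcal Q(B),
\]
with equality only if $f$ is constant. In that case the Reeb field generates the rotations $z\mapsto e^{it}z$, so $A=0$. Theorem~\ref{main1} then shows that $\Omega$ is biholomorphic to $B$. By H.~Cartan's theorem on circular domains, $\Omega$ is a linear image of $B$. This is false for $\epsilon\ne0$, because $q$ is not a Hermitian form.
\end{proof}

\section{Appendix}

For completeness we derive the Euler equation from Lemma~\ref{l:basic}. For $n=1$ it is due to Hammond \cite{H}.

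\begin{prop}\label{p:euler}
Let $\Omega_t$ be a smooth family of bounded strictly pseudoconvex domains in $\C^N$, whose boundaries move with velocity $X$ at $t=0$. Then
\[
\frac{d}{dt}\Big|_{t=0}\log\mathcal Q(\Omega_t)=N\int_M\Big(\frac a{\mu(M)}-\frac1{V(\Omega)}\Big)\,\iota_XdV .
\]
\end{prop}

\begin{proof}
By Gray's stability theorem we may parametrize $\partial\Omega_t$ by contactomorphisms from $M$. This changes $X$ only by a tangential field, which does not affect $\iota_XdV|_M$.

The Fefferman forms pull back to $e^{\kappa_t}\theta$, and $\Theta$ pulls back to $\zeta_t=\theta\wedge\sigma_t$ with $\iota_\xi\sigma_t=0$. The contraction of $\zeta_t$ with the Reeb field of $e^{\kappa_t}\theta$ is $e^{-\kappa_t}\sigma_t$ modulo $\theta$. Hence \eqref{e:mu} gives
\[
e^{(N+1)\kappa_t}\,d\mu=i^{n^2}\theta\wedge\sigma_t\wedge\bar\sigma_t .
\]
Differentiating at $t=0$ we obtain
\[
(N+1)\,\dot\kappa\,d\mu=2\re\big(i^{n^2}\dot\zeta\wedge\bar\sigma\big).
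\]
If $Z$ is the $(1,0)$ part of $X$, then $\dot\zeta=d(\iota_Z\Theta)$. By Lemma~\ref{l:basic},
\[
\frac d{dt}\Big|_{t=0}\mu(\partial\Omega_t)=N\int_M\dot\kappa\,d\mu=\frac{2N}{N+1}\re\int_Ma\,\iota_ZdV=\frac N{N+1}\int_Ma\,\iota_XdV .
\]
The derivative of the volume is $\int_M\iota_XdV$, and the formula follows from \eqref{e:quot}.
\end{proof}

\end{document}
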